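\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}

\renewcommand{\mod}{\operatorname{mod}\nolimits}
\newcommand{\add}{\operatorname{add}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\RHom}{\operatorname{RHom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\CM}{\operatorname{CM}\nolimits}
\newcommand{\Spec}{\operatorname{Spec}\nolimits}
\newcommand{\Sym}{\operatorname{Sym}\nolimits}
\newcommand{\Tr}{\operatorname{Tr}\nolimits}
\newcommand{\coh}{\operatorname{coh}\nolimits}
\newcommand{\ord}{\operatorname{ord}\nolimits}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\cy}{{\mathcal Y}}
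\newcommand{\dd}{{\mathcal D}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\bl}{{\mathbf L}}
\newcommand{\br}{{\mathbf R}}
\newcommand{\la}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Cluster tilting for non-Gorenstein singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n$-cluster tilting Cohen-Macaulay modules, $n\ge2$, over non-Gorenstein isolated singularities of dimension $d\ge3$. When $d\le 2n+1$ we show that they exist only for $n=d-2$, $d-1$ or $d$. The middle value is that of non-commutative crepant resolutions. For the other two values we give a necessary and sufficient condition for existence in terms of birational geometry. The cluster tilting object is then unique, and its endomorphism algebra is derived equivalent to a resolution of the singularity. We obtain examples for all partitions of $n+2$ into parts of size at least two, and we show that exactly two non-Gorenstein singularities of dimension four or five have a $2$-cluster tilting object. For $d\ge2n+2$ we prove restrictions which exclude, in particular, all quotient singularities.
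\end{abstract}

\section*{Introduction}

The existence of a cluster tilting object in a category of Cohen-Macaulay modules can be a question of birational geometry. Building on work of Van den Bergh \cite{V1,V2} and Iyama \cite{I2}, Burban, Iyama, Keller and Reiten \cite{BIKR} showed that an isolated compound Du Val singularity has such an object precisely when it has a small resolution, and deduced a criterion for plane curves. Iyama's higher Auslander-Reiten theory \cite{I1} defines $n$-cluster tilting objects in $\CM(R)$ for every $n\ge1$ and every Cohen-Macaulay isolated singularity $R$. The case $n=1$ is finite Cohen-Macaulay type, and \cite{BIKR} concerns $n=2$. The basic problem is to decide for which $R$ and $n$ these objects exist.

For a singular Gorenstein ring of dimension $d$ there are only two sources. The higher translation is $\tau_n=\Omega^{n+1-d}$, and it permutes the non-free summands of an $n$-cluster tilting object. If $n=d-1$, we are dealing with non-commutative crepant resolutions, which have a large literature (see \cite{V2,NV}). Otherwise the object is periodic, so that all Betti numbers are bounded, $R$ is a hypersurface and $n\le2$.

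This argument breaks down when $R$ is not Gorenstein, since then one $\tau_n$-orbit is not periodic: it starts at the canonical module $\omega$ and ends at $R$. In dimension at least three, the examples we know of are non-commutative crepant resolutions, such as those of quotient singularities \cite{I1}, and the two rings of finite type found by Auslander and Reiten \cite{AR}.

In this article we determine what this orbit can be. For $n\ge2$ and $d\le2n+1$ we prove that
$$n=d-1+\eps\qquad\mbox{with }\eps\in\{-1,0,1\}.$$
For $\eps=\pm1$ we show that an $n$-cluster tilting object exists if and only if $\Spec R$ has a resolution whose exceptional fibre is a projective space $\pp^m$, whose canonical bundle is $\oo(\eps)$, and which satisfies one vanishing condition. So $\eps$ is the degree of the canonical class, and the crepant case $\eps=0$ has a neighbour on each side. The orbit of $\omega$ turns out to be Beilinson's collection $\Omega^j(j)$, and there are no other summands. The criterion gives new examples in every dimension, and it leads to complete lists in several cases. For instance, the only non-Gorenstein singularities of dimension four or five with a $2$-cluster tilting object are the third Veronese ring in four variables and the ring of $2\times3$ matrices of rank at most one.

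The resolution is the blow-up of $\omega$ or of its dual. The main point is that rigidity forces every summand of the cluster tilting object to become locally free on this blow-up. After that we follow the strategy of Bridgeland, King and Reid \cite{BKR}, with the regularity criterion of Bridgeland and Iyengar \cite{BI}. Beilinson's collection \cite{Be} was used to resolve determinantal varieties in \cite{BLV}, and non-crepant resolutions of surfaces were related to Cohen-Macaulay modules in \cite{IW}.

We do not settle the range $d\ge2n+2$, where we expect no examples. There we prove a lower bound for discrepancies, in the spirit of the rationality theorem of Stafford and Van den Bergh \cite{SV}. It leaves only two narrow possibilities, and it completes the classification for quotient singularities.

The results are stated in section \ref{main}. In section \ref{values} we find the possible values of $n$. The two directions of the criterion are proved in sections \ref{converse} and \ref{direct}. Section \ref{examples} contains the examples and the explicit lists, and section \ref{large} deals with large dimension.

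Modules are finitely generated right modules unless stated otherwise, and $D$ denotes Matlis duality.

\section{Main results}\label{main}

Let $(R,\m)$ be a complete local Cohen-Macaulay isolated singularity of dimension $d\ge3$, with $R/\m=k\subset R$ algebraically closed of characteristic zero. Then $R$ is a normal domain. We put $X=\Spec R$ and $U=X\setminus\{\m\}$, and we write $M^*=\Hom_R(M,R)$ and $M^\dagger=\Hom_R(M,\omega)$. A reflexive module is determined by its restriction to $U$. For reflexive $M$ and $N$ we put $M\cdot N=(M\otimes_RN)^{**}$. We also write $\omega^{[1]}=\omega$ and $\omega^{[-1]}=\omega^*$.

\begin{definition}
An object $G\in\CM(R)$ is \emph{$n$-cluster tilting} if
\begin{align*}
\add G&=\{M\in\CM(R)\mid\Ext^i_R(G,M)=0\mbox{ for }0<i<n\}\\
&=\{M\in\CM(R)\mid\Ext^i_R(M,G)=0\mbox{ for }0<i<n\}.
\end{align*}
\end{definition}

We use the following results of Iyama about such an object $G$.
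\begin{itemize}
\item[(F1)] We have $R,\omega\in\add G$. In the definition it suffices to check the first equality \cite[Prop.~2.2.2]{I1}.
\item[(F2)] The translations $\tau_nM=(\Omega^d\Tr\Omega^{n-1}M)^\dagger$ and $\tau_n^-M=\Omega^d\Tr\Omega^{n-1}(M^\dagger)$ give inverse bijections between the indecomposable summands of $G$ other than $R$ and those other than $\omega$ \cite[Th.~1.4.1, Th.~2.3]{I1}.
\item[(F3)] Every $M\in\CM(R)$ has a resolution $0\to M_{n-1}\to\cdots\to M_0\to M\to0$ with $M_i\in\add G$ which stays exact under $\Hom_R(G,\ )$. The algebra $\End_R(G)$ has finite global dimension \cite[Th.~2.2.3, Lem.~2.2.4]{I1}.
\item[(F4)] The depth of $\End_R(G)$ is at least $\min(d,n+1)$ \cite[Prop.~2.5.1]{I1}.
\end{itemize}
The $(d-1)$-cluster tilting objects are exactly the Cohen-Macaulay generators which give non-commutative crepant resolutions \cite[Th.~5.2.1]{I2}. Our first result, proved in section \ref{values}, shows how far $n$ can be from $d-1$.

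\begin{theorem}\label{main1}
Assume that $R$ is not Gorenstein and that $\CM(R)$ has an $n$-cluster tilting object, where $n\ge2$ and $d\le2n+1$. Then $n$ is $d-2$, $d-1$ or $d$.
\end{theorem}

The two outer values correspond to the following resolutions.

\begin{definition}\label{linear}
Let $\eps=\pm1$. A \emph{linear resolution of degree $\eps$} of $X$ is a regular integral closed subscheme $B\subset\pp^m_R$, $m\ge1$, such that $B\to X$ is an isomorphism over $U$ and
\begin{itemize}
\item[(a)] the closed fibre $Z$ of $B$ is all of $\pp^m_k$,
\item[(b)] $\omega_B\simeq\oo_B(\eps)$,
\item[(c)] $H^i(B,\oo_B(-i))=0$ for all $i\ge1$.
\end{itemize}
\end{definition}

We write $\Omega^j(t)$ for the pull-back to $B$ of $\Omega^j_{\pp^m_k}(t)$. The following criterion is our central result. It is proved in sections \ref{converse} and \ref{direct}.

\begin{theorem}\label{main2}
Let $\eps=\pm1$ and assume that $n=d-1+\eps$ is at least $2$. The following conditions are equivalent.
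\begin{itemize}
\item[(a)] $R$ is not Gorenstein and $\CM(R)$ has an $n$-cluster tilting object.
\item[(b)] $X$ has a linear resolution $B$ of degree $\eps$.
\end{itemize}
In this case $B$ is the blow-up of $\omega^{[\eps]}$, and there is exactly one basic $n$-cluster tilting object, namely
$$G=\bigoplus_{j=0}^m\Gamma(B,\Omega^j(j+\delta)),\qquad\delta=\tfrac{1+\eps}2.$$
It has $m+1$ indecomposable summands, and $\dd^b(\mod\End_R(G))\simeq\dd^b(\coh B)$.
\end{theorem}

For a vector bundle $\cn$ on $\pp^m$, let $R(\cn)=\prod_{t\ge0}H^0(\pp^m,\Sym^t\cn)$. If $\cn$ is ample, this is an isolated singularity of dimension $m+\operatorname{rank}\cn$. Recall that $\cn$ is \emph{$0$-regular} if $H^i(\cn(-i))=0$ for $i\ge1$. In section \ref{examples} we prove the following.

\begin{theorem}\label{main3}
Let $\eps=\pm1$ and $n=d-1+\eps\ge2$.
\begin{itemize}
\item[(a)] Let $m\ge1$ and let $\cn$ be an ample $0$-regular bundle on $\pp^m$ of rank $d-m$ and degree $m+1+\eps$. Then $R(\cn)$ is Cohen-Macaulay, is not Gorenstein, and has an $n$-cluster tilting object.
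\item[(b)] A non-Gorenstein $\mathbb Q$-Gorenstein ring $R$ has an $n$-cluster tilting object if and only if it is the Veronese subring of degree $d+\eps$ of $k[[x_1,\dots,x_d]]$.
\end{itemize}
Moreover, in low dimensions we have the following for non-Gorenstein $R$.
\begin{itemize}
\item[(c)] If $d$ is $4$ or $5$, then $R$ has a $2$-cluster tilting object if and only if it is the third Veronese subring of $k[[x_1,\dots,x_4]]$ or the quotient of $k[[x_{11},\dots,x_{23}]]$ by the $2\times2$ minors of $(x_{ij})$.
\item[(d)] If $d=3$, then $R$ has a $3$-cluster tilting object if and only if it is the fourth Veronese subring of $k[[x_1,x_2,x_3]]$, or it is defined by the $2\times2$ minors of a $2\times3$ matrix of non-units of $k[[x_1,\dots,x_5]]$ and the blow-up of $\omega$ is regular.
\end{itemize}
\end{theorem}

For $\cn=\oo(b_1)\oplus\cdots\oplus\oo(b_q)$ the conditions in (a) read $b_i\ge1$ and $\sum(b_i+1)=n+2$. Hence every partition of $n+2$ into parts of size at least two gives a toric example in dimension $n+2$ and, for $n\ge3$, another in dimension $n$.

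Our last theorem, proved in section \ref{large}, concerns the remaining range.

\begin{theorem}\label{main4}
Assume that $R$ is not Gorenstein and that $\CM(R)$ has an $n$-cluster tilting object, where $d\ge2n+2$. Then one of the following holds.
\begin{itemize}
\item[(a)] $d=2n+2$ and $R$ is not $\mathbb Q$-Gorenstein.
\item[(b)] $R$ is $\mathbb Q$-Gorenstein, and every divisor over the closed point has log discrepancy greater than $d/2$.
\end{itemize}
\end{theorem}

We do not know whether either case occurs. Neither occurs for quotient singularities, which gives the following complete answer.

\begin{corollary}\label{main5}
Let $R$ be a non-Gorenstein isolated quotient singularity and $n\ge2$. Then $\CM(R)$ has an $n$-cluster tilting object if and only if $n=d-1$, or $n=d-1+\eps$ with $\eps=\pm1$ and $R$ is the Veronese ring of degree $d+\eps$.
\end{corollary}

\section{The possible values of $n$}\label{values}

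In this section $G$ is an $n$-cluster tilting object. We first compute the translations.

\begin{lemma}\label{tau}
Let $M\in\add G$.
\begin{itemize}
\item[(a)] If $d\ge n+2$, then $\tau_n^-M\simeq\Omega^{d-n-1}(M\cdot\omega^*)$ up to free summands.
\item[(b)] Let $d=n$, and let $0\to K\to F_0\to M\to0$ be exact with $F_0$ free. Then $0\to K\cdot\omega\to F_0\cdot\omega\to M\cdot\omega\to0$ is exact, and $K\cdot\omega\simeq\tau_nM$ up to summands $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
If $M'$ has free resolution $F_\bullet$ and $\Ext^i_R(M',R)=0$ for $0<i<n$, then
$$0\to M'^*\to F_0^*\to\cdots\to F_n^*\to\Tr\Omega^{n-1}M'\to0$$
is exact.

(a) Take $M'=M^\dagger$. We have $\Ext^i_R(M^\dagger,R)=\Ext^i_R(\omega,M)$, and $(M^\dagger)^*=M\cdot\omega^*$. So $M\cdot\omega^*$ is an $(n+1)$-st syzygy of $\Tr\Omega^{n-1}M^\dagger$.

(b) Take $M'=M$. The cokernel $C$ of $M^*\to F_0^*$ is a $d$-th syzygy of $\Tr\Omega^{d-1}M$. Hence $C$ is Cohen-Macaulay, and $0\to C^\dagger\to(F_0^*)^\dagger\to(M^*)^\dagger\to0$ is exact. This is the required sequence.
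\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Both $\omega$ and $L=\omega^*$ need at least two generators.

We first show that $\Ext^d_R(\omega,R)\neq0$, so that $n\le d$ (cf.\ \cite{HH}). We have $\RHom_R(\omega,R)=\RHom_R(\omega\Lo_R\omega,\omega)$, and $\Tor_i^R(\omega,\omega)$ has finite length for $i>0$. By local duality $\Ext^d_R(\omega,R)=DH^0_\m(\omega\otimes_R\omega)$. If $\sigma$ and $\sigma'$ are part of a minimal generating set of $\omega$, then $\sigma\otimes\sigma'-\sigma'\otimes\sigma$ vanishes on $U$ and is non-zero modulo $\m$. This proves the claim.

It remains to exclude $2\le s\le n$, where $s=d-n-1$. Let $F_\bullet\to L$ be a minimal free resolution, and let $e_1,e_2\in F_0$ be basis elements with images $\varphi_1,\varphi_2\in L$. Consider
$$\xi\colon\omega\to\Omega L\subset F_0,\qquad\xi(\sigma)=\varphi_1(\sigma)e_2-\varphi_2(\sigma)e_1.$$
If $\xi$ lifted to $F_1$, its coordinate $\varphi_1$ would lie in $\m L$. So it does not lift, and $\Ext^1_R(\omega,\Omega^2L)\neq0$. Since $\Ext^i_R(\omega,R)=0$ for $0<i<n$, we have injections
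$$\Ext^1_R(\omega,\Omega^2L)\hookrightarrow\Ext^2_R(\omega,\Omega^3L)\hookrightarrow\cdots\hookrightarrow\Ext^{s-1}_R(\omega,\Omega^sL).$$
By Lemma \ref{tau}(a) for $M=R$, the module $\Omega^sL$ lies in $\add G$. The last group is therefore zero, as $0<s-1<n$. This is a contradiction.
\end{proof}

\section{Cluster tilting objects from resolutions}\label{converse}

In this section we prove the implication (b)$\Rightarrow$(a) of Theorem \ref{main2}. We refer to \cite[1.8]{La} for Castelnuovo-Mumford regularity.

\begin{lemma}\label{regular}
Let $B\subset\pp^m_R$ be an integral closed subscheme which is isomorphic to $X$ over $U$ and satisfies Definition \ref{linear}(c). Put $\ct=\bigoplus_{j=0}^m\Omega^j(j)$.
\begin{itemize}
\item[(a)] $\Ext^i_B(\ct,\ct(t))=0$ for $i\ge\max(1,1-t)$, and $\ct$ is a tilting bundle.
\item[(b)] $\Gamma(B,\oo_B(1))$ is generated by the coordinates, and the ideal of $B$ is generated by linear forms.
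\end{itemize}
\end{lemma}

\begin{proof}
The sheaf $\oo_B$ is $0$-regular, so $H^i(B,\oo_B(t))=0$ for $i\ge1$ and $t\ge-i$. Also $\Gamma(B,\oo_B)=R$, since $R$ is normal.

(a) On $\pp^m_k$ the bundle $\Omega^j(j)^\vee$ is $0$-regular and $\Omega^l(l)$ is $1$-regular. Their tensor product is $1$-regular, so it has a resolution whose $p$-th term is a sum of copies of $\oo(-1-p)$. The resolution is locally split and stays exact on $B$. The vanishing follows from $H^{i+p}(B,\oo_B(t-1-p))=0$. The bundle $\ct$ generates by \cite{Be}, because $B\to\pp^m_k$ is affine.

(b) The first assertion is Mumford's lemma. The ideal sheaf of $B$ is $1$-regular by the long exact cohomology sequence, and this gives the second.
\end{proof}

We also need a standard way to recognise rigidity from the endomorphism algebra.

\begin{lemma}\label{grade}
Let $G,M\in\CM(R)$ with $R\in\add G$, and put $\la=\End_R(G)$. Then $\Ext^i_R(G,M)=0$ for $0<i<n$ if and only if $\Ext^i_\la(S,\Hom_R(G,M))=0$ for all $i\le n$ and all simple $\la$-modules $S$ other than the top of $\Hom_R(G,R)$.
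\end{lemma}

\begin{proof}
Let $e\in\la$ be an idempotent belonging to a summand $R$, so that the simple modules in question are those with $Se=0$. The functor $\Hom_R(G,\ )$ is right adjoint to $N\mapsto Ne$. Hence $\RHom_\la(S,\RHom_R(G,M))=0$, and
$$\Ext^{i+1}_\la(S,\Hom_R(G,M))=\Hom(S,(\tau_{\ge1}\RHom_R(G,M))[i]).$$
Let $l>0$ be minimal with $\Ext^l_R(G,M)\neq0$. The right hand side vanishes for $i<l$, and for $i=l$ it is $\Hom_\la(S,\Ext^l_R(G,M))$. This is non-zero for some $S$, since $\Ext^l_R(G,M)$ has finite length and is killed by $e$. If there is no such $l$, all these groups vanish.
\end{proof}

\begin{proposition}\label{construct}
Let $B$ be a linear resolution of degree $\eps$, and put $G_j=\Gamma(B,\Omega^j(j+\delta))$. Then $G=\bigoplus_{j=0}^mG_j$ is a basic $(d-1+\eps)$-cluster tilting object with indecomposable summands $G_j$, and $\End_R(G)$ is derived equivalent to $B$. Moreover $R$ is not Gorenstein, and $B$ is the blow-up of $\omega^{[\eps]}$.
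\end{proposition}

\begin{proof}
Put $n=d-1+\eps$. The tilting bundle $\ct(\delta)$ has the summands $\oo_B(\delta)$ and $\Omega^m(m+\delta)=\oo_B(\delta-1)$. These are $\oo_B$ and $\omega_B$, in some order. So $R\Gamma(B,\ct(\delta))=G$, and by Grothendieck duality $\RHom_R(G,\omega)=\RHom_B(\ct(\delta),\omega_B)$ is concentrated in degree zero. Thus $G$ is Cohen-Macaulay, and $\{G_0,G_m\}=\{R,\omega\}$.

Let $\la=\End_B(\ct)$. By Lemma \ref{regular}(a), the complex $\RHom_R(\la,\omega)=\RHom_B(\ct,\ct(\eps))$ has no cohomology in degrees above $1$. Hence $\la$ has depth at least $d-1\ge2$, so it is reflexive and $\la=\End_R(G)$. In particular $\Gamma(B,\oo_B(1))$ is reflexive, so it is $\omega^{[\eps]}$, and $B$ is its blow-up by Lemma \ref{regular}(b).

We identify $\dd^b(\coh B)$ with $\dd^b(\mod\la)$ by $\RHom_B(\ct(\delta),\ )$. Since $B$ is regular, $\la$ has finite global dimension. Put
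$$S_j=\oo_Z(j+\delta-m-1)[m-j]\qquad(0\le j\le m).$$
Bott's formula shows that $\RHom_B(\Omega^l(l+\delta),S_j)$ is $k$ for $l=j$ and zero otherwise. It follows that the $G_j$ are indecomposable and pairwise non-isomorphic, and that the $S_j$ are the corresponding simple $\la$-modules. As $m\ge1$, we get $R\not\simeq\omega$.

We have $S_j(1)=S_{j+1}[1]$ for $j<m$. Hence $S_j\otimes\omega_B[d]=S_{j+\eps}[n+1]$ whenever $G_j\neq R$, and then $j+\eps$ runs through all indices $l$ with $G_l\neq\omega$. Serre duality gives
\begin{equation}\label{serre}
D\Ext^i_\la(S_j,N)\simeq\Ext^{n+1-i}_\la(N,S_{j+\eps})\qquad(G_j\neq R,\ N\in\mod\la).
\end{equation}
Taking $N=\la$ and using Lemma \ref{grade}, we find $\Ext^i_R(G,G)=0$ for $0<i<n$.

Conversely let $M\in\CM(R)$ with $\Ext^i_R(G,M)=0$ for $0<i<n$, and put $N=\Hom_R(G,M)$. By Lemma \ref{grade} and (\ref{serre}) we have $\Ext^i_\la(N,S_l)=0$ for $i\ge1$ and $G_l\neq\omega$. So in positive degrees the minimal projective resolution of $N$ contains only copies of $\Hom_R(G,\omega)$. Multiplying it by the idempotent of $R$, we obtain an exact sequence $0\to W\to M_0\to M\to0$, where $M_0\in\add G$ and $W$ has a finite resolution by $\add\omega$. It splits because $M$ is Cohen-Macaulay. Thus $M\in\add G$, and we conclude by (F1).
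\end{proof}

\section{Resolutions from cluster tilting objects}\label{direct}

In this section $R$ is not Gorenstein, $\eps=\pm1$, and $G$ is an $n$-cluster tilting object with $n=d-1+\eps\ge2$. We put $N=\omega^{[\eps]}$. To treat both signs at once, let
$$G'=G\ \mbox{ if }\eps=-1,\qquad G'=G\cdot\omega^*\ \mbox{ if }\eps=1.$$
Put $\cy=\add G'$ and $\la=\End_R(G')=\End_R(G)$.

\begin{lemma}\label{ladder}
\begin{itemize}
\item[(a)] $R$ and $N^*$ belong to $\cy$.
\item[(b)] Let $Y\in\cy$, and let
\begin{equation}\label{cover}
0\to Y'\to F\xrightarrow{p}Y\cdot N\to0
\end{equation}
be exact with $F$ free. Then $Y'\in\cy$, and every map from an object of $\cy$ to $Y\cdot N$ factors through $p$.
\item[(c)] Every indecomposable non-free object of $\cy$ is a summand of such a $Y'$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from (F1). If $\eps=-1$, then $Y'$ is $\tau_n^-Y$ up to free summands by Lemma \ref{tau}(a), and $\Ext^1_R(G,Y')=0$ because $n\ge2$. If $\eps=1$, put $M=Y\cdot\omega\in\add G$. By Lemma \ref{tau}(b) the sequence (\ref{cover}) stays exact after twisting by $\omega$, and $Y'\cdot\omega$ is $\tau_nM$ up to summands $\omega$. So $\Ext^1_R(G,Y'\cdot\omega)=0$, and twisting does not change homomorphisms between reflexive modules. In both cases (b) and (c) now follow from (F2).
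\end{proof}

Let $\varphi_0,\dots,\varphi_m$ be minimal generators of $N$, so $m\ge1$, and let $V$ be their $k$-span. Let $B\subset\pp^m_R$ be the closure of the section $U\to\pp^m_R$ which they define. This is the blow-up of $N$. It is integral, and its local rings at closed points have dimension $d$. Let $Z$ be its closed fibre and $\iota\colon U\to B$ the inclusion. We shall show that $B$ is a linear resolution.

For $Y\in\cy$ define a torsion-free coherent sheaf $\wt Y$ on $B$ by letting $\wt Y(1)$ be the subsheaf of $\iota_*((Y\cdot N)|_U)$ generated by $Y\cdot N$. This is an additive functor, which takes $R$ to $\oo_B$ and $N^*$ to $\oo_B(-1)$. The next result is the key step.

\begin{proposition}\label{bundles}
Let $Y,Y_1\in\cy$.
\begin{itemize}
\item[(a)] $\wt Y$ is locally free, and (\ref{cover}) induces an exact sequence
$$0\to\wt{Y'}\to F\otimes\oo_B\to\wt Y(1)\to0.$$
\item[(b)] For each point $b\in B$ there is a map $Y\to F$ such that $\wt Y\to F\otimes\oo_B$ is a split injection near $b$.
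\item[(c)] $\Hom_B(\wt{Y_1},\wt Y)=\Hom_R(Y_1,Y)$ and $\Hom_B(\wt{Y_1},\wt Y(1))=\Hom_R(Y_1,Y\cdot N)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $0\neq\varphi\in V$, and work on the open set $B_\varphi$ where $\varphi$ generates $\oo_B(1)$. These sets cover $B$. By Lemma \ref{ladder}(b), multiplication $\varphi\colon Y\to Y\cdot N$ factors as $pa$ for some $a\colon Y\to F$. Let $a'\colon Y\cdot N\to F\cdot N$ be the twist of $a$. The matrix $a'p\colon F\to F\cdot N$ has entries in $N$, so
$$u=\varphi^{-1}a'p$$
is an endomorphism of $F\otimes\oo_{B_\varphi}$. From $pa=\varphi$ we get $pu=p$, and hence $u^2=u$. The map $a$ is generically injective, so $u$ and $p\colon F\otimes\oo_{B_\varphi}\to\wt Y(1)$ have the same kernel. Since $p$ is surjective, $\wt Y(1)$ is isomorphic to the image of the idempotent $u$, and is locally free.

The kernel of $p$ contains $\wt{Y'}$. It is the image of $1-u=\varphi^{-1}(\varphi-a'p)$, and $\varphi-a'p$ maps $F$ into $Y'\cdot N$. So the kernel equals $\wt{Y'}$. This proves (a). Part (b) holds because the composite $\wt Y\xrightarrow{a}F\otimes\oo_B\xrightarrow{p}\wt Y(1)$ is $\varphi$.

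In (c), restriction to $U$ embeds each left hand side into the right hand side. The first embedding is surjective by functoriality. The second is surjective since every map $Y_1\to Y\cdot N$ factors through $F$.
\end{proof}

Put $\cg=\wt{G'}$, so that $\End_B(\cg)=\la$. By (F3) we have adjoint functors
$$\bl=-\Lo_\la\cg\colon\dd^b(\mod\la)\to\dd^b(\coh B),\qquad\br=\RHom_B(\cg,\ ).$$
Consider the $\la$-bimodule $T=\Hom_B(\cg,\cg(1))=\Hom_R(G',G'\cdot N)$ and the functor $\Psi=-\Lo_\la T$. Take (\ref{cover}) for $Y=G'$. It gives a projective resolution
\begin{equation}\label{resT}
0\to\Hom_R(G',Y')\to\Hom_R(G',F)\to T\to0.
\end{equation}
By Proposition \ref{bundles}(a), the natural map $T\Lo_\la\cg\to\cg(1)$ is an isomorphism. Hence
\begin{equation}\label{twist}
\bl(\Psi M)\simeq(\bl M)(1).
\end{equation}

Let $\nu=-\Lo_\la\RHom_R(\la,\omega)$ be the Nakayama functor. It is an autoequivalence of $\dd^b(\mod\la)$, being the composite of the dualities $\RHom_\la(\ ,\la)$ and $\RHom_R(\ ,\omega)$. By local duality, $\nu[d]$ is a Serre functor on the subcategory $\dd_{\rm fl}(\la)$ of complexes with cohomology of finite length.

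\begin{lemma}\label{nakayama}
The functor $\Psi$ is an autoequivalence, and $\nu\simeq\Psi^\eps$.
\end{lemma}

\begin{proof}
Let $\eps=1$. Then $\la$ is Cohen-Macaulay by (F4), so $\RHom_R(\la,\omega)=\la^\dagger$. The reflexive bimodules $\la^\dagger$ and $T$ are isomorphic on $U$ by the trace pairing, hence isomorphic.

Let $\eps=-1$. We have $\nu T=\RHom_R(C,\omega)$, where by (\ref{resT})
$$C=\RHom_\la(T,\la)=[\Hom_R(F,G)\to\Hom_R(Y',G)]$$
is placed in degrees $0$ and $1$. The first term is Cohen-Macaulay. The second has depth at least $d-1$ by (F4), and the cokernel has finite length. It follows that $\RHom_R(C,\omega)$ is concentrated in degree zero. This module has depth at least $d-1$, since its $\omega$-dual $C$ lives in degrees $0$ and $1$. So it is a reflexive bimodule, and on $U$ it is $\la$ by the trace pairing. Thus $\nu T\simeq\la$ as bimodules, and $\nu\Psi\simeq\mathrm{id}$.
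\end{proof}

We now use the following theorem of Bridgeland and Iyengar \cite[Th.~1.1]{BI}. Let $A$ be a noetherian local ring of dimension $d$ containing a field, and let $C_d\to\cdots\to C_0$ be a complex of finitely generated free $A$-modules with homology of finite length. If the residue field is a direct summand of $H_0(C)$, then $A$ is regular and $H_i(C)=0$ for $i>0$.

\begin{proposition}\label{points}
The scheme $B$ is regular, and $\bl\br k(b)\to k(b)$ is an isomorphism for every closed point $b\in B$.
\end{proposition}

\begin{proof}
The module $M_b=\br k(b)=\Hom_B(\cg,k(b))$ has finite length and is killed by $\m$. By Proposition \ref{bundles}(b) it is generated by the one-dimensional space $\Hom_B(\oo_B,k(b))$. Hence $\End_\la(M_b)=k$.

Passing to right adjoints in (\ref{twist}) gives $\Psi\br\simeq\br((\ )(1))$. So $\Psi M_b\simeq M_b$, and $\nu M_b\simeq M_b$ by Lemma \ref{nakayama}. For a simple module $S$ we obtain $\Ext^i_\la(M_b,S)=D\Ext^{d-i}_\la(S,M_b)$, which vanishes for $i>d$. Thus $\bl M_b$ is a complex of vector bundles in homological degrees $0,\dots,d$.

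Composition defines a map $M_b\otimes_\la T\to\Hom_B(\cg,k(b)(1))$. Its image contains the generator $\oo_B\to k(b)(1)$, and both sides are isomorphic to $M_b$, so it is bijective. Let $\varphi\in V$ vanish at $b$. Then $x\otimes\varphi=0$ for all $x\in M_b$. In other words, the morphism $M_b\to\Psi M_b$ induced by the bimodule map $\varphi\colon\la\to T$ is zero. Applying $\bl$, we see that multiplication $\varphi\colon\bl M_b\to(\bl M_b)(1)$ is zero.

The ideal of $b$ is generated by $\m$ and these linear forms $\varphi$. So it kills the homology of $\bl M_b$. Moreover $\Hom(\bl M_b,k(b))=\End_\la(M_b)=k$, whence $H_0(\bl M_b)=k(b)$. Now apply the theorem of Bridgeland and Iyengar to $\oo_{B,b}$.
\end{proof}

\begin{proposition}\label{tilting}
$\cg$ is a tilting bundle on $B$, and $\omega_B\simeq\oo_B(\eps)$.
\end{proposition}

\begin{proof}
Let $\dd_Z(B)$ be the subcategory of $\dd^b(\coh B)$ of complexes supported on $Z$. We use the criterion \cite[Th.~2.3, 2.4]{BKR}: an exact functor between non-zero triangulated categories with Serre functors is an equivalence if it has a left adjoint, its target is indecomposable, and on a spanning class it is fully faithful in all degrees and commutes with the Serre functors.

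We apply this to $\br\colon\dd_Z(B)\to\dd_{\rm fl}(\la)$ and the spanning class of all $k(b)$. Full faithfulness on this class is Proposition \ref{points}, and we have seen that $\nu M_b\simeq M_b$. The target is indecomposable, because every simple $\la$-module is a composition factor of the indecomposable module $M_b$. So $\br$ is an equivalence between these subcategories.

Hence the cone of $\la\to\br\cg$ becomes zero after tensoring with the Koszul complex on a system of parameters of $R$. By Nakayama's lemma it is zero, that is, $\Ext^i_B(\cg,\cg)=0$ for $i>0$. Put $P=\Hom_R(G',R)$. By (\ref{twist}) we have $\oo_B(t)\simeq\bl\Psi^tP$ for all $t\in\mathbb Z$, so $\cg$ generates.

Finally, Grothendieck duality gives $\br\omega_B=\RHom_R(R\Gamma(B,\cg),\omega)=\nu P$. Therefore $\omega_B\simeq\bl\Psi^\eps P\simeq\oo_B(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In view of Proposition \ref{construct}, it remains to check conditions (a) and (c) of Definition \ref{linear} and to identify $G$.

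We prove by induction on $t\ge0$ that
$$H^i(B,\wt Y(-t))=0\qquad\mbox{for all }i>t\mbox{ and }Y\in\cy.$$
For $t=0$ this holds because $\cg$ is tilting and contains $\oo_B$. Let $t\ge1$. The statement for $t-1$ and $Y=N^*$ says that $H^i(B,\oo_B(-t))=0$ for $i\ge t$. This covers $Y=R$. By Lemma \ref{ladder}(c) it remains to treat the modules $Y'$ in (\ref{cover}), and for these we use the exact sequence
$$0\to\wt{Y'}(-t)\to F\otimes\oo_B(-t)\to\wt Y(1-t)\to0.$$
Along the way we have shown condition (c).

By Lemma \ref{regular}(b), the ideal of $B$ is generated by linear relations among $\varphi_0,\dots,\varphi_m$. These have coefficients in $\m$, since the generators are minimal. This gives condition (a), so $B$ is a linear resolution of degree $\eps$.

Suppose that $\Omega^j(j)=\wt Y$ for some $Y\in\cy$ and $j<m$, as is the case for $j=0$. Consider the Koszul sequence
$$0\to\Omega^{j+1}(j+1)\to{\textstyle\bigwedge^{j+1}}V\otimes\oo_B\to\Omega^j(j+1)\to0.$$
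The left hand term has no $H^1$ by Lemma \ref{regular}(a). So taking global sections gives a sequence of the form (\ref{cover}), and $\Omega^{j+1}(j+1)=\wt{Y'}$ by Proposition \ref{bundles}. By induction $\ct\in\add\cg$. Both bundles are tilting, so $\add\ct=\add\cg$. Since $G=\Gamma(B,\cg(\delta))$ by Proposition \ref{bundles}(c), we get $\add G=\add\Gamma(B,\ct(\delta))$.
\end{proof}

\section{Examples and classification}\label{examples}

We first read off information about $R$ from the exceptional fibre. Let $B$ be a linear resolution of degree $\eps$. Put $I=\m\oo_B$, and let $\cn=I/I^2$ be the conormal bundle of $Z=\pp^m$. It is globally generated of rank $d-m$. By adjunction it has degree $m+1+\eps$.

\begin{lemma}\label{conormal}
\begin{itemize}
\item[(a)] The multiplicity of $R$ is at least $3$. It equals $c_1(\cn)$ if $m=1$, and $c_1(\cn)^2-c_2(\cn)$ if $m=2$.
\item[(b)] If $m\ge2$ and $\cn=\bigoplus\oo(b_i)$, then $R\simeq R(\cn)$ and all $b_i$ are positive.
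\end{itemize}
\end{lemma}

\begin{proof}
(a) A Cohen-Macaulay ring of multiplicity at most two is a hypersurface, and $R$ is not Gorenstein. On the blow-up of $B$ along $Z$, the ideal $\m$ defines the exceptional divisor $\pp(\cn)$. So the multiplicity is the top self-intersection number of $\oo_{\pp(\cn)}(1)$ \cite[4.3]{Fu}, which is as stated.

(b) Line bundles on $\pp^m$ have no $H^1$. By the theorem on formal functions, $H^1(B,I^t(l))=0$ for all $t$ and $l$. So the inclusion $\oo_Z\to\cn(-b_i)$ lifts to a section $u_i$ of $I(-b_i)$. The forms in the coordinates of $\pp^m$, multiplied by monomials in the $u_i$, define a ring homomorphism $R(\cn)\to R$. The ring $R$ is complete for the filtration by the ideals $H^0(B,I^t)$, whose graded pieces are $H^0(Z,\Sym^t\cn)$. Hence this homomorphism is bijective. We have $b_i\ge0$, and if $b_i=0$ then $R$ is a power series ring in $u_i$ over a subring. This is impossible for a singular isolated singularity.
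\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(a) Let $B$ be the base change to $R=R(\cn)$ of $\Spec_{\pp^m}\Sym\cn$. As $\cn$ is ample and globally generated, $B$ is a closed subscheme of $\pp^m_R$, its closed fibre is $\pp^m$, and it is isomorphic to $X$ over $U$. We have $\omega_B=\omega_{\pp^m}\otimes\det\cn=\oo_B(\eps)$. Each $\Sym^t\cn$ is a summand of $\cn^{\otimes t}$ and is therefore $0$-regular, which gives Definition \ref{linear}(c). In particular $\oo_B$ and $\omega_B$ have no higher cohomology, so $R$ is Cohen-Macaulay by duality. Now apply Theorem \ref{main2}.

(b) The Veronese ring is $R(\oo(d+\eps))$ with $m=d-1$, so it is covered by (a). Conversely, let $B$ be a linear resolution of a $\mathbb Q$-Gorenstein ring. A power of $\oo_B(1)$ is trivial on $U$ but not on $Z$. So $Z$ is a divisor, $m=d-1$ and $\cn=\oo(d+\eps)$. Apply Lemma \ref{conormal}(b).

(c) The case $d=5$ is excluded by Theorem \ref{main1}. The two rings listed are $R(\oo_{\pp^3}(3))$ and $R(\oo_{\pp^2}(1)^{\oplus2})$, so they are covered by (a). Conversely, let $d=4$ and let $B$ be a linear resolution of degree $-1$. Then $c_1(\cn)=m$, so $m\neq1$ by Lemma \ref{conormal}(a). If $m=3$, then $\cn=\oo(3)$.

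If $m=2$, then $\cn$ has rank two and $c_2(\cn)\le1$, again by Lemma \ref{conormal}(a). A general section of $\cn$ vanishes at $c_2(\cn)$ points. If there is no such point, then $\cn=\oo\oplus\oo(2)$, contrary to Lemma \ref{conormal}(b). So there is an exact sequence $0\to\oo\to\cn\to I_x(2)\to0$, where $I_x$ is the ideal of a point. It shows that $\cn(-1)$ has a non-zero section and that $\cn(-2)$ has none. As $c_1(\cn(-1))=c_2(\cn(-1))=0$, this section vanishes nowhere and $\cn=\oo(1)^{\oplus2}$. In both cases Lemma \ref{conormal}(b) identifies $R$.

(d) Let $B$ be a linear resolution of degree $1$. If $m=2$, then $\cn=\oo(4)$ and $R$ is the Veronese ring. If $m=1$, then $R$ has multiplicity $3$. Not being Gorenstein, it has Artinian reduction $k[x,y]/(x,y)^2$. By the Hilbert-Burch theorem it is defined by the minors of a $2\times3$ matrix.

Conversely, for such a ring the matrix presents $\omega$. So $\pp(\omega)$ is cut out of $\pp^1\times\Spec k[[x_1,\dots,x_5]]$ by three sections of $\oo(1)$. It is the union of $U$ and $\pp^1$, hence an integral complete intersection, and so it is the blow-up $B$ of $\omega$. Adjunction gives $\omega_B=\oo_B(1)$. The group $H^1(B,\oo_B(-1))$ is a quotient of the corresponding group of the ambient space, which is zero. Thus $B$ is a linear resolution as soon as it is regular.
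\end{proof}

Here are some further examples and comments.
\begin{itemize}
\item[(a)] The ring of $t\times(t+1)$ matrices of rank at most one, $t\ge2$, has dimension $2t$. Its two small resolutions are linear of degrees $-1$ and $1$. So it has both a $(2t-2)$-cluster tilting object and a $2t$-cluster tilting object. For $t=2$ these resolutions form Kawamata's flip \cite{Ka}.
\item[(b)] The bundle $\cn$ need not split. For $\cn=T_{\pp^m}\oplus\oo(1)$ we obtain a $(2m+1)$-cluster tilting object in dimension $2m+1$.
\item[(c)] The bundle $\cn$ need not be ample. For every $l\ge1$, the minors of
$$\begin{pmatrix}x_1&x_2&x_3\\x_2&x_3+x_5^l&x_4\end{pmatrix}$$
define a threefold as in Theorem \ref{main3}(d), with $3$-cluster tilting object $R\oplus\omega$. For $l\ge2$ we have $\cn=\oo\oplus\oo(3)$.
\item[(d)] Proposition \ref{construct} also holds for $d=3$ and $n=1$. For $\cn=\oo_{\pp^2}(2)$ it recovers the theorem of \cite{AR} that the Veronese cone has finite type.
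\end{itemize}

\section{Singularities of large dimension}\label{large}

In this section $G$ is an $n$-cluster tilting object and $c=d-n-2\ge0$. We refer to \cite{KM} for singularities of pairs.

Let $\pi\colon Y\to X$ be a projective resolution which is an isomorphism over $U$, and let $E\subset Y$ be a prime divisor over the closed point. A non-zero $\varphi\in\omega^*$ defines an anticanonical divisor $D_\varphi$ on $X$ and a rational section of $\omega_Y^{-1}$. The discrepancy of $E$ with respect to $(X,D_\varphi)$ is $-\ord_E\varphi$. Let $a_E$ be its maximum over all $\varphi$, and put $w_E=\ord_E\m$.

\begin{proposition}\label{discrepancy}
We have $a_E\ge c\,w_E$.
\end{proposition}

\begin{proof}
Write $a=a_E$ and $w=w_E$. For a closed point $y\in E$ put $O=\oo_{Y,y}$, and for $M\in\CM(R)$ put $\check M=\Hom_R(M^*,O)$. This is the stalk of the reflexive sheaf $(\pi^*M^*)^\vee$, and there is a natural map $M\to\check M$. We choose $y$ so general that $\check G$ is free, $E$ is regular at $y$, and the closed fibre is $E$ near $y$. Let $t,y_1,\dots,y_{d-1}$ be regular parameters of $O$, with $t$ an equation of $E$. Let $\omega_O$ be the stalk of $\omega_Y$. Then $\check\omega=t^a\omega_O$.

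The ring $C=O/(y_1,\dots,y_{d-1})$ is a discrete valuation ring. It is finite over $R$: its closure in $Y$ is a curve not contained in the closed fibre, and $R$ is complete. We construct a resolution of the $R$-module $C$.

The kernel $K$ of a free cover $G_0\to C$ has depth two. Take a Cohen-Macaulay approximation $0\to W\to M\to K\to0$ \cite{AB}. Then $W$ has finite injective dimension and depth three. So it has a resolution $W_{d-3}\to\cdots\to W_0$ by $\add\omega$ whose differentials have entries in $\m$. Let $M_\bullet\to M$ be as in (F3). The map $W\to M$ lifts to $W_\bullet\to M_\bullet$, and the cone of this lift resolves $K$. We obtain an exact sequence
$$0\to G_{d-1}\to\cdots\to G_1\to G_0\to C\to0,\qquad G_j=M_{j-1}\oplus W_{j-2}\in\add G\quad(j\ge1).$$
For $j\ge n+1$ we have $G_j\in\add\omega$, and $G_{j+1}\to G_j$ has entries in $\m$.

Put $P_j=\check G_j$ for $j\le n+1$, and $P_j=t^{-(j-n-1)w}\check G_j$ for $j\ge n+1$. Since $\m O\subset t^wO$, these form a complex of free $O$-modules. It is augmented to $C$, because $G_0$ is free and $C$ has no $t$-torsion. Lift the identity of $C$ to a chain map $f$ from $P_\bullet$ to the Koszul complex on $y_1,\dots,y_{d-1}$. Write $G_{d-1}=\omega^b$. The top component of $f$ satisfies
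\begin{equation}\label{gain}
f(\omega_O^b)\subset t^{cw-a}O.
\end{equation}

Let $\mathfrak p$ be the kernel of $R\to C$. It lies in $U$, so $R_{\mathfrak p}$ is the localisation of $O$ at $(y_1,\dots,y_{d-1})$, and its residue field $\kappa$ is the fraction field of $C$. Over $R_{\mathfrak p}$, the map $f$ is a homotopy equivalence from $G_\bullet$ to the Koszul complex. Let $z\in\omega^b\otimes\kappa$ be the image of the top Koszul generator under a homotopy inverse. Then $f(z)=1$.

The Koszul complex identifies $\Ext^{d-1}_{R_{\mathfrak p}}(\kappa,\omega_{\mathfrak p})$ with $\omega\otimes\kappa$, and $\Ext^{d-1}_Y(C,\omega_Y)$ with the lattice $\omega_O\otimes C$ in it. Each projection $G_{d-1}\to\omega$ defines a class in $\Ext^{d-1}_R(C,\omega)$, whose localisation is the corresponding coordinate of $z$. Grothendieck duality gives $\Ext^{d-1}_R(C,\omega)=\Ext^{d-1}_Y(C,\omega_Y)$, compatibly with restriction to $U$. Hence $z\in\omega_O^b\otimes C$. Now (\ref{gain}) gives $1\in t^{cw-a}C$, that is, $a\ge cw$.
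\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Suppose that $R$ is $\mathbb Q$-Gorenstein. Each $D_\varphi$ is $\mathbb Q$-Cartier, and passes through the closed point because $R$ is not Gorenstein. So the log discrepancy of $E$ is greater than $a_E+1\ge d-n-1\ge d/2$. This is case (b).

Suppose that $R$ is not $\mathbb Q$-Gorenstein. By \cite[Th.~3.8]{Ar}, $R$ is the completed local ring of an affine variety at its only singular point $x$. We now let $X$ denote this variety. Take a log resolution, isomorphic over $X\setminus\{x\}$, on which $\omega^*$ and the ideal of $x$ become invertible. Let $D_1,D_2$ be general anticanonical divisors and $H_i$ general hyperplane sections through $x$. By Proposition \ref{discrepancy} and Bertini's theorem, $(X,\frac12D_1+\frac12D_2)$ is klt, and
$$(X,\ D_1+H_1+\cdots+H_c+\eta H_{c+1})$$
is log canonical for small $\eta>0$.

Because of the klt pair, there are small projective birational morphisms $X^\pm\to X$ such that $\pm K_{X^\pm}$ is relatively ample \cite{BCHM}, \cite[Ex.~90]{K2}, \cite[Lem.~6.2]{KM}. Let $e^\pm\ge1$ be the dimensions of their fibres over $x$. The log canonical pair above pulls back crepantly to $X^\pm$. On both varieties the $H_i$ contain the fibre. On $X^+$ so does $D_1$, since it is negative on every curve in the fibre.

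Add $e^\pm$ general very ample divisors. The pairs stay log canonical, and these divisors meet at a point of the fibre. If a pair is log canonical at a point lying on all boundary components, and these and the canonical divisor are $\mathbb Q$-Cartier, then the sum of the coefficients is at most the dimension \cite[Th.~18.22]{K1}. Hence $1+c+\eta+e^+\le d$ and $c+\eta+e^-\le d$. This means $e^+\le n$ and $e^-\le n+1$.

Let $X'$ be the normalisation of the graph of $X^-\dashrightarrow X^+$. The pull-backs of $K_{X^+}$ and $K_{X^-}$ to $X'$ differ, because one is positive on some contracted curve and the other is non-positive on all of them. So $X'\to X$ contracts a divisor. This divisor maps finitely into the product of the two fibres, whence $d-1\le e^++e^-\le2n+1$. This is case (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{main5}]
Write $R=k[[x_1,\dots,x_d]]^\Gamma$, where $\Gamma$ acts linearly and freely outside the origin. Then $R$ is $\mathbb Q$-Gorenstein. An element $g\neq1$ of $\Gamma$ defines a divisor over the closed point whose log discrepancy is at most the age of $g$, and the ages of $g$ and $g^{-1}$ add up to $d$. So Theorem \ref{main4} gives $d\le2n+1$ whenever an $n$-cluster tilting object exists. The assertion follows from Theorems \ref{main1} and \ref{main3}(b), together with the fact that $k[[x_1,\dots,x_d]]$ is $(d-1)$-cluster tilting \cite[Th.~2.5]{I1}.
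\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem[AB]{AB} M. Auslander, R.-O. Buchweitz, \emph{The homological theory of maximal Cohen-Macaulay approximations}, M\'em. Soc. Math. France 38 (1989), 5--37.

\bibitem[AR]{AR} M. Auslander, I. Reiten, \emph{The Cohen-Macaulay type of Cohen-Macaulay rings}, Adv. Math. 73 (1989), 1--23.

\bibitem[Be]{Be} A. Beilinson, \emph{Coherent sheaves on $\pp^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978), 214--216.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BI]{BI} T. Bridgeland, S. Iyengar, \emph{A criterion for regularity of local rings}, C. R. Math. Acad. Sci. Paris 342 (2006), 723--726.

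\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem[BLV]{BLV} R.-O. Buchweitz, G. Leuschke, M. Van den Bergh, \emph{Non-commutative desingularization of determinantal varieties I}, Invent. Math. 182 (2010), 47--115.

\bibitem[BIKR]{BIKR} I. Burban, O. Iyama, B. Keller, I. Reiten, \emph{Cluster tilting for one-dimensional hypersurface singularities}, Adv. Math. 217 (2008), 2443--2484.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HH]{HH} D. Hanes, C. Huneke, \emph{Some criteria for the Gorenstein property}, J. Pure Appl. Algebra 201 (2005), 4--16.

\bibitem[I1]{I1} O. Iyama, \emph{Higher-dimensional Auslander-Reiten theory on maximal orthogonal subcategories}, Adv. Math. 210 (2007), 22--50.

\bibitem[I2]{I2} O. Iyama, \emph{Auslander correspondence}, Adv. Math. 210 (2007), 51--82.

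\bibitem[IW]{IW} O. Iyama, M. Wemyss, \emph{The classification of special Cohen-Macaulay modules}, Math. Z. 265 (2010), 41--83.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Small contractions of four dimensional algebraic manifolds}, Math. Ann. 284 (1989), 595--600.

\bibitem[K1]{K1} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).

\bibitem[K2]{K2} J. Koll\'ar, \emph{Exercises in the birational geometry of algebraic varieties}, in: Analytic and algebraic geometry, IAS/Park City Math. Ser. 17, Amer. Math. Soc., 2010, 495--524.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[NV]{NV} A. Nordskova, M. Van den Bergh, \emph{NCCRs of cones over del Pezzo surfaces}, arXiv:2604.11319.

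\bibitem[SV]{SV} J. T. Stafford, M. Van den Bergh, \emph{Noncommutative resolutions and rational singularities}, Michigan Math. J. 57 (2008), 659--674.

\bibitem[V1]{V1} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004), 423--455.

\bibitem[V2]{V2} M. Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004, 749--770.

\end{thebibliography}

\end{document}
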